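\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{convent}[theorem]{Convention}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title{Summability of $\gamma$-elements and the conformal dimension of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-elementary word-hyperbolic group and let $p>1$. We show that the reduced Gamma element $\gamma_r\in KK(C^*_r(\Gamma),\C)$ has a representative which is $p$-summable over $\C\Gamma$ if and only if $p$ is strictly larger than the Ahlfors regular conformal dimension of $\partial\Gamma$. The same exponents serve for the whole $\gamma$-part of the $K$-homology of $C^*_r(\Gamma)$.
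\end{abstract}

\section{Introduction}

The boundary of a non-elementary hyperbolic group $\Gamma$ carries a canonical quasisymmetry class of metrics. The infimum of the Hausdorff dimensions of the Ahlfors regular metrics in this class is the conformal dimension
\begin{equation}
Q=\operatorname{Confdim}(\partial\Gamma).
\end{equation}
This quasi-isometry invariant goes back to Pansu \cite{Pa} and Bourdon--Pajot \cite{BP}. It is closely related to the $\ell^p$-cohomology of $\Gamma$ \cite{BK2}.

The group also carries a canonical $K$-homology class of index one, the reduced Gamma element
\begin{equation}
\gamma_r\in KK(C^*_r(\Gamma),\C),
\end{equation}
which comes from the work of Kasparov and Skandalis \cite{KS}. A Fredholm module $(H,\pi,F)$ representing it is called $p$-summable over $\C\Gamma$ if $F^2-1$, $F-F^*$ and the commutators $[F,\pi(g)]$, $g\in\Gamma$, lie in the Schatten ideal $\ell^p(H)$. In noncommutative geometry the exponent $p$ plays the part of a dimension \cite{Co}, so one would like to know how small it can be.

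Cabrera and Puschnigg \cite{CP} proved that it can be taken finite. If the Cayley graph of $(\Gamma,S)$ is $\delta$-hyperbolic, they obtain all exponents
\begin{equation}\label{CPbound}
p>20\delta\cdot\log(1+|S|)\cdot(1+|S|)^{2\delta}.
\end{equation}
Earlier, Emerson and Nica \cite{EN} had reached $p>\max\{2,\operatorname{visdim}\partial X\}$ for torsion-free groups of Euler characteristic zero satisfying a regularity condition. Here $X$ is a geometric model of $\Gamma$, and the visual dimension of its boundary is at least $Q$. For higher rank lattices, Puschnigg \cite{Pu} showed that no nonzero class is finitely summable over the group ring.

In this paper we determine the optimal exponent for every non-elementary hyperbolic group. For $p>1$ we prove (Theorem \ref{main}) that
\begin{equation}\label{iff}
\gamma_r\text{ has a representative which is $p$-summable over }\C\Gamma
\quad\Longleftrightarrow\quad p>Q.
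\end{equation}
Thus the infimum of the admissible exponents $p\geq1$ is $\max\{1,Q\}$. One always has $Q\leq3\delta\log_2|S|$, which removes the exponential factor from \eqref{CPbound}. The existence statement holds for all classes in the $\gamma$-part of $K^*(C^*_r(\Gamma))$, and it holds with the weak ideal $\ell^{Q,\infty}$ if the conformal dimension is attained. The nonexistence statement holds for all classes of nonzero index.

The construction starts from the version of the Kasparov--Skandalis bimodule given in \cite{CP}. Its matrix coefficients, as functions of the base point, extend continuously to the boundary. We approximate them by functions with $p$-summable gradient, which are provided by a construction of Elek \cite{El} and Bourdon--Pajot \cite{BP}. Approximation by Lipschitz data on the boundary also underlies the results of \cite{EN}.

Most of our work goes into the converse. As in \cite{Pu}, we regard $g\mapsto\pi(g)F\pi(g)^{-1}-F$ as a cocycle with values in $\ell^p(H)$. A nonzero index forces finitely many matrix coefficients of this cocycle to vary by a definite amount along every path which crosses a large sphere of $\Gamma$. Their gradients therefore bound a combinatorial modulus, and such moduli compute $Q$ by a theorem of Keith--Kleiner and Carrasco Piaggio \cite{Ca1}. The difficulty is that $\pi$ is an arbitrary tempered representation. The polynomial loss in the Haagerup inequality is too large for this argument, and we replace that inequality by the estimate
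\begin{equation}
\sum_{|g|\leq N}\|Y\pi(g)u\|^r\leq C_r\,(N+1)\,\|Y\|_r^r\,\|u\|^r,\qquad r>2,\quad Y\in\ell^r(H).
\end{equation}
It is precise enough to exclude the endpoint $p=Q$ as well.

Among exponents $p\geq1$ one case is not completely decided, namely $p=Q=1$. There we exclude the modules whose representation is contained in a multiple of the regular one, as are those of \cite{CP}, but not modules on arbitrary tempered representations. We also leave aside the question from \cite{EN} whether the $\gamma$-part is always all of $K^*(C^*_r(\Gamma))$.

\tableofcontents

\section{Boundaries of hyperbolic groups}

\subsection{Hyperbolic groups}

Throughout, $\Gamma$ is a non-elementary hyperbolic group with a finite symmetric generating set $S$. Each side of a geodesic triangle in the Cayley graph lies in the $\delta$-neighbourhood of the other two, where $\delta$ is a positive integer. We write $d$ for the left invariant word metric, $|g|=d(e,g)$, $B_N=\{g:|g|\leq N\}$, and
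\[
(x|y)_z=\tfrac12\big(d(x,z)+d(y,z)-d(x,y)\big),\qquad (x|y)=(x|y)_e .
\]
The distance from $e$ to a geodesic joining $x$ and $y$ lies between $(x|y)$ and $(x|y)+2\delta$. With $\kappa=3\delta$ this gives
\begin{equation}\label{hyp}
(x|z)\geq\min\{(x|y),(y|z)\}-\kappa .
\end{equation}

\begin{convent}
For each $g\neq e$ we choose a neighbour of length $|g|-1$. Iterating the choice gives a geodesic $e=g(0),g(1),\ldots,g(|g|)=g$. We call its vertices, $g$ included, the {\bf ancestors} of $g$, and we call $g$ a {\bf descendant} of each of them. Constants may depend on $(\Gamma,S)$ without mention.
\end{convent}

Two descendants of $x$ have Gromov product at least $|x|$. Two applications of \eqref{hyp} show that
\begin{equation}\label{fellow}
d(g(l),h(l))\leq2\max\{l-(g|h),0\}+4\kappa\qquad\text{for }l\leq\min\{|g|,|h|\}.
\end{equation}

We recall some standard facts about the boundary \cite{GH}, \cite{BuS}. Put $\lambda=2^{-1/\kappa}$. By \eqref{hyp} and Frink's metrization lemma there is a metric $d_v$ on $\Gamma$ with
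\begin{equation}\label{visual}
\tfrac14\lambda^{(g|h)}\leq d_v(g,h)\leq\lambda^{(g|h)}\qquad(g\neq h).
\end{equation}
Its completion is the compactification $\overline\Gamma=\Gamma\cup\partial\Gamma$, and it induces a visual metric on $\partial\Gamma$. By \cite{Coo} this visual metric is Ahlfors regular of dimension at most $\kappa\log_2|S|$. In particular it is doubling and uniformly perfect. Every $g$ lies at bounded distance from a geodesic ray starting at $e$, so we can fix points $\xi_g\in\partial\Gamma$ with
\begin{equation}\label{xig}
d_v(g,\xi_g)\leq C\lambda^{|g|}.
\end{equation}
If $l\mapsto\xi(l)$ denotes a geodesic ray from $e$ to $\xi\in\partial\Gamma$, then
\begin{equation}\label{rays}
(\xi(l)|\zeta(l'))=\min\{l,l',(\xi|\zeta)\}+O(1).
\end{equation}

\subsection{Conformal dimension}

A metric $\theta$ on $\partial\Gamma$ is {\bf quasisymmetric} to $d_v$ if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
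\begin{equation}\label{qs}
\frac{\theta(\xi,\zeta)}{\theta(\xi,\zeta')}\leq\eta\left(\frac{d_v(\xi,\zeta)}{d_v(\xi,\zeta')}\right)\qquad(\xi\neq\zeta').
\end{equation}
It is {\bf Ahlfors $q$-regular} if some measure gives mass comparable to $t^q$ to all balls of radius $t\leq\operatorname{diam}_\theta\partial\Gamma$.

\begin{definition}
The {\bf conformal dimension} $Q$ of $\partial\Gamma$ is the infimum of the numbers $q>0$ for which there is an Ahlfors $q$-regular metric quasisymmetric to $d_v$.
\end{definition}

Taking $\theta=d_v$ shows that $Q\leq3\delta\log_2|S|$.

Let $\mathcal F$ be a family of nonempty finite subsets of a set $V$. A weight $\rho:V\to[0,\infty)$ is {\bf admissible} for $\mathcal F$ if $\sum_{v\in\omega}\rho(v)\geq1$ for all $\omega\in\mathcal F$. Its {\bf $p$-mass} is $\sum_v\rho(v)^p$. The {\bf $p$-modulus} of $\mathcal F$ is the infimum of the $p$-masses of admissible weights. In these definitions a path is identified with its set of vertices.

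Fix sufficiently large parameters $\Lambda,a>1$ and maximal $a^{-m}$-separated subsets $Z_0\subset Z_1\subset\cdots$ of $(\partial\Gamma,d_v)$. Join two points of $Z_m$ by an edge if the balls of radius $\Lambda a^{-m}$ around them meet. For $\xi\in Z_m$ consider the paths in the graph $Z_{m+k}$ which lead from the ball $B(\xi,a^{-m})$ to the complement of $B(\xi,2a^{-m})$. Let $\Mod_p(k)$ be the supremum, over $m$ and $\xi$, of the $p$-moduli of these families. The following theorem holds for all compact, doubling, uniformly perfect metric spaces.

\begin{theorem}[Keith--Kleiner, Carrasco Piaggio \cite{Ca1}; see also \cite{Mu}]\label{KKC}
\[
Q=\inf\{p>0:\ \liminf_{k\to\infty}\Mod_p(k)=0\}.
\]
\end{theorem}

\subsection{Chains and their moduli}

We transfer these moduli from the boundary to the group. From now on $D$ denotes an integer with $D\geq4\kappa$.

\begin{definition}
An {\bf $(n,D)$-chain} is a finite sequence $\omega=(g_0,\ldots,g_m)$ in $\Gamma$ such that, for all $i$,
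\[
\big||g_i|-n\big|\leq D,\qquad d(g_{i-1},g_i)\leq D,\qquad (g_0|g_m)\leq D.
\]
The $p$-modulus of the family of all $(n,D)$-chains is denoted by $M_p(n,D)$.
\end{definition}

\begin{lemma}\label{compare}
There is $D_0\geq4\kappa$ such that $\lim_nM_p(n,D_0)=0$ implies $Q\leq p$, for every $p>0$.
\end{lemma}

\begin{proof}
Let $l_m$ be the integer part of $m\log a/\log\lambda^{-1}$. Given $\xi\in Z_m$ and $k$, put $x=\xi(l_m)$ and define
\[
\psi:Z_{m+k}\to\Gamma,\qquad\psi(\zeta)=x^{-1}\zeta(l_{m+k}).
\]
All bounds below are independent of $m$, $k$ and $\xi$. The fibres of $\psi$ have diameter $O(a^{-m-k})$, hence bounded cardinality by the doubling property.

Take a path as in the definition of $\Mod_p(k)$ and stop it when it first leaves $B(\xi,2a^{-m})$. Its vertices satisfy $(\zeta|\xi)\geq l_m-O(1)$. Consecutive vertices have Gromov product at least $l_{m+k}-O(1)$, and its endpoints have Gromov product at most $l_m+O(1)$. By \eqref{rays} its image under $\psi$ consists of elements of length $l_k+O(1)$, has bounded steps, and has endpoints at distance at least $2l_k-O(1)$. So the image is an $(l_k,D_0)$-chain for a fixed $D_0$. Pulling back weights by $\psi$ gives $\Mod_p(k)\leq CM_p(l_k,D_0)$, and Theorem \ref{KKC} applies.
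\end{proof}

Near each of its points, a chain contains translates of chains of all smaller depths.

\begin{lemma}\label{local}
Let $z$ be a point of an $(n,D)$-chain $\omega$, let $3D\leq l\leq n-3D$, and put $x=z(l)$. Then $\omega$ has a segment $\omega'$ such that $x^{-1}\omega'$ is an $(n-l,7D)$-chain and
\begin{equation}\label{annulus}
|(g|z)-l|\leq2D,\qquad d(g(l),x)\leq5D\qquad\text{for all }g\in\omega'.
\end{equation}
\end{lemma}

\begin{proof}
The function $g\mapsto(g|z)$ changes by at most $D$ at each step of $\omega$. At $z$ its value is at least $l+2D$. By \eqref{hyp} its value at one of the endpoints is at most $D+\kappa\leq l-D$. Walk from $z$ towards that endpoint. Let $g''$ be the first point where the value is at most $l-D$, and let $g'$ be the last point before $g''$ where it is at least $l+D$. The segment $\omega'$ between $g'$ and $g''$ satisfies the first inequality of \eqref{annulus}. The second one follows from \eqref{fellow}.

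For $g\in\omega'$ we have $(g|x)\geq l-2D-\kappa$ by \eqref{hyp}, so
\[
n-l-D\leq d(x,g)\leq n-l+6D.
\]
Moreover $\min\{(g''|g'),(g'|z)\}\leq(g''|z)+\kappa\leq l$, which forces $(g'|g'')\leq l$. Hence $d(g',g'')\geq2(n-l-D)$ and $(g'|g'')_x\leq7D$.
\end{proof}

The next proof uses the submultiplicativity of combinatorial moduli, as in \cite{BK1} and \cite{Ca1}.

\begin{lemma}\label{open}
Let $p>1$. If $\liminf_nM_p(n,D)=0$ for every $D$, then $Q<p$.
\end{lemma}

\begin{proof}
Put $D=D_0$ and $b=|B_{5D}|$. We claim that
\begin{equation}\label{submult}
M_q(l+k,D)\leq b^{q-1}M_q(l,D)\,M_q(k,7D)\qquad(q\geq1,\quad l,k\geq3D).
\end{equation}
Let $\rho_1$ and $\rho_2$ be admissible for the $(l,D)$-chains and the $(k,7D)$-chains respectively. Put $\rho(g)=0$ for $|g|<l$, and otherwise
\[
\rho(g)=\sum_{x:\ d(x,g(l))\leq5D}\rho_1(x)\rho_2(x^{-1}g).
\]
The $q$-mass of $\rho$ is at most $b^{q-1}$ times the product of those of $\rho_1$ and $\rho_2$. Let $\omega=(g_i)$ be an $(l+k,D)$-chain. Then $\bar\omega=(g_i(l))$ is an $(l,D)$-chain, by \eqref{fellow} and because passing to ancestors does not increase Gromov products. Lemma \ref{local} shows that each $x\in\bar\omega$ contributes at least $\rho_1(x)$ to $\sum_{g\in\omega}\rho(g)$. So $\rho$ is admissible, which proves \eqref{submult}.

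By hypothesis there are $k\geq3D$ and a finitely supported weight $\rho_2$, admissible for the $(k,7D)$-chains, with $b^{p-1}\sum\rho_2^p<1$. The same inequality holds for some $q\in(1,p)$ in place of $p$. Now \eqref{submult} gives $M_q(n,D_0)\to0$, and $Q\leq q$ by Lemma \ref{compare}.
\end{proof}

\begin{prop}\label{criterion}
Let $p>1$. Suppose that for each $D$ there is a weight $\rho$ on $\Gamma$ with the following properties.
\begin{itemize}
\item[a)] It is admissible for the $(n,D)$-chains for all large $n$.
\item[b)] There is $C_D>0$ such that $\sum_{g\in B_N}\rho(g)^p\leq C_D(N+1)$ for all $N$.
\item[c)] For each $\epsilon>0$ there is $t>0$ such that $\sum_{g\in B_N}\min\{\rho(g),t\}^p\leq\epsilon(N+1)$ for all $N$.
\end{itemize}
Then $Q<p$.
\end{prop}

\begin{proof}
Fix $D$ and put $\Sigma_n=\{g:||g|-n|\leq D\}$. Averaging over $n$ shows that for a function $\varphi\geq0$
\begin{equation}\label{average}
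\sum_{B_N}\varphi\leq C(N+1)\text{ for all }N\quad\Longrightarrow\quad\liminf_n\sum_{\Sigma_n}\varphi\leq(2D+1)C.
\end{equation}

We first show that the chains through a given point have small modulus. This uses the classical device of nested annuli (compare \cite[Section 2]{Ca2}). By a), b) and \eqref{average}, all applied with $7D$, there is $C'$ such that $M_p(k,7D)<C'$ for infinitely many $k$. Given $J$, choose such integers $3D\leq k_1<\cdots<k_J$ with gaps larger than $4D$, and corresponding admissible weights $\rho_j$ of $p$-mass at most $C'$. For $n\geq k_J+3D$ and $z\in\Sigma_n$ put
\[
\rho^z(g)=J^{-1}\rho_j\big(z(n-k_j)^{-1}g\big)\qquad\text{if }|(g|z)-(n-k_j)|\leq2D,
\]
and put $\rho^z(g)=0$ if there is no such $j$. The $J$ regions involved are disjoint. So the $p$-mass of $\rho^z$ is at most $C'J^{1-p}$, and by Lemma \ref{local} it is admissible for the $(n,D)$-chains through $z$.

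Now let $\rho$ be the weight belonging to $D$, let $\epsilon>0$, and take $t$ from c). Apply \eqref{average} to $\epsilon^{-1}\min\{\rho,t\}^p+C_D^{-1}\rho^p$. With $A=4D+3$ and $E_n=\{z\in\Sigma_n:\rho(z)>t\}$ we find infinitely many $n$ such that
\[
\sum_{\Sigma_n}\min\{\rho,t\}^p\leq A\epsilon,\qquad|E_n|\leq AC_Dt^{-p}.
\]
For large $n$ the weight $1_{\Sigma_n}\min\{\rho,t\}$ is admissible for the $(n,D)$-chains which avoid $E_n$. The maximum of this weight and the $\rho^z$, $z\in E_n$, is thus admissible for all $(n,D)$-chains. Consequently
\[
\liminf_nM_p(n,D)\leq A\epsilon+AC_Dt^{-p}\,C'J^{1-p}.
\]
Let $J\to\infty$, then let $\epsilon\to0$, and apply Lemma \ref{open}.
\end{proof}

\section{Tempered representations}

A unitary representation of $\Gamma$ is {\bf tempered} if it extends to $C^*_r(\Gamma)$. We call it {\bf subregular} if it is contained in a multiple of the regular representation. Hilbert spaces are separable, and $\|\cdot\|_r$ is the norm of $\ell^r(H)$.

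\subsection{Intercepting geodesics}

In a hyperbolic graph a single ball of bounded radius meets a fixed proportion of the geodesics between the points of a given finite set \cite{CDV}. We need a related statement, in which one endpoint is arbitrary and the proportion is close to one.

\begin{lemma}\label{net}
There is a constant $C$ with the following property. For every finitely supported probability measure $\mu$ on $\Gamma$ and every $0<t\leq1$ there is a set $A\subset\Gamma$ with $|A|\leq C/t$ such that
\begin{equation}\label{unblocked}
\mu\{y:\ (x|y)_a>2\kappa\text{ for all }a\in A\}\leq t\qquad\text{for every }x\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Put $t'=t/|B_{6\kappa+1}|$. We select $A$ among the ancestors of the points of the support of $\mu$, in order of decreasing length. Let $W(z)$ be the set of descendants $y$ of $z$ such that $y(l)\notin A$ for $|z|<l\leq|y|$. It depends only on the decisions made for elements longer than $z$. We put $z$ into $A$ if $\mu(W(z))>t'$ or $z=e$. The sets $W(a)$, $a\in A$, are disjoint, so $|A|\leq1+1/t'$. For all $z\notin A$ we have $\mu(W(z))\leq t'$.

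Fix $x$. Among the $a\in A$ with $(a|x)\geq|a|-\kappa$, of which $e$ is one, choose $a_0$ of maximal length $l$. Let $y$ belong to the set in \eqref{unblocked}. We use the identity
\begin{equation}\label{identity}
(x|y)_a=\big(|a|-(a|x)\big)+\big((x|y)-(a|y)\big).
\end{equation}
If $(x|y)\leq(a_0|x)$, then for $a=a_0$ both brackets are at most $\kappa$, which is excluded. So $(x|y)>(a_0|x)\geq l-\kappa$, and \eqref{hyp} gives
\begin{equation}\label{near}
|y|\geq(a_0|y)\geq l-2\kappa.
\end{equation}

Let $a\in A$ be an ancestor of $y$. Then \eqref{identity} reads $(x|y)_a=(x|y)-(a|x)$, so $(x|y)>(a|x)+2\kappa$. As $(a|x)\geq\min\{|a|,(x|y)\}-\kappa$, it follows that $(a|x)\geq|a|-\kappa$. Hence $|a|\leq l$. Also $y\notin A$, because $(x|y)_y=0$.

The point $z=y(\min\{l+1,|y|\})$ therefore satisfies $z\notin A$ and $y\in W(z)$. By \eqref{near} and \eqref{hyp} we have $(z|a_0)\geq l-3\kappa$, whence $d(z,a_0)\leq6\kappa+1$. So the set in \eqref{unblocked} is covered by at most $|B_{6\kappa+1}|$ sets of measure at most $t'$.
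\end{proof}

\subsection{Estimates of matrix coefficients}

\begin{theorem}\label{coeff}
For each $r>2$ there is a constant $C_r$ such that
\begin{equation}\label{key}
\sum_{g\in B_N}\|Y\pi(g)u\|^r\leq C_r\,(N+1)\,\|Y\|_r^r\,\|u\|^r
\end{equation}
for all tempered representations $(\pi,H)$, all $u\in H$, $Y\in\ell^r(H)$ and $N\geq0$.
\end{theorem}

The factor $N+1$ is optimal, as the representation on $\ell^2(\Gamma/\langle g\rangle)$ shows for $g$ of infinite order. For $r=2$ the sum can be of order $N^3$, because the Haagerup inequality is sharp \cite{Ni}.

\begin{proof}
Let $\|u\|=1$. Both sides depend only on $|Y|$, so $Y$ may take its values in another Hilbert space.

Suppose first that $\pi$ is the left regular representation on $\ell^2(\Gamma,K)$ for a Hilbert space $K$, and that $u$ has finite support. For $j\geq1$ let $A_j$ be the set which Lemma \ref{net} attaches to $\mu(y)=\|u(y)\|^2$ and $t=2^{-j}$. Put
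\[
\Omega_{g,j}=\{y\in\Gamma:\ (e|y)_{ga}\leq2\kappa\text{ for some }a\in A_j\}.
\]
By \eqref{unblocked} with $x=g^{-1}$, the part of $\pi(g)u$ outside $\Omega_{g,j}$ has squared norm at most $2^{-j}$. Let $v_{g,j}$ be the restriction of $\pi(g)u$ to $\Omega_{g,j}\setminus\bigcup_{i<j}\Omega_{g,i}$. Then
\begin{equation}\label{pieces}
\pi(g)u=\sum_{j\geq1}v_{g,j},\qquad\|v_{g,j}\|^2\leq2^{1-j}.
\end{equation}

We count the overlaps of the sets $\Omega_{g,j}$. The condition $(e|y)_b\leq2\kappa$ means that $(b|y)\geq|b|-2\kappa$. For fixed $y$, two such elements $b$ of equal length are at distance at most $6\kappa$ by \eqref{hyp}. For fixed $a$ and $g\in B_N$ the length of $ga$ takes at most $2N+1$ values. So each $y$ lies in at most $(2N+1)|B_{6\kappa}||A_j|\leq C2^j(N+1)$ of the sets $\Omega_{g,j}$, $g\in B_N$. For every vector $w$ we obtain
\begin{equation}\label{bessel}
\sum_{g\in B_N}|\langle w,v_{g,j}\rangle|^2\leq2^{1-j}\sum_{g\in B_N}\|1_{\Omega_{g,j}}w\|^2\leq2C(N+1)\|w\|^2.
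\end{equation}
Jensen's inequality gives $\|Yv\|^r\leq\|v\|^{r-2}\langle|Y|^rv,v\rangle$. Applying \eqref{bessel} to the eigenvectors of $|Y|$, we find
\[
\sum_{g\in B_N}\|Yv_{g,j}\|^r\leq2^{(1-j)(r-2)/2}\cdot2C(N+1)\|Y\|_r^r.
\]
As $r>2$, the $r$-th roots of these bounds are summable over $j$. So \eqref{key} follows from \eqref{pieces} and Minkowski's inequality.

Now let $\pi$ be any tempered representation. Every state of $C^*_r(\Gamma)$ is a weak-$*$ limit of convex combinations of vector states of the regular representation. Hence $g\mapsto\langle\pi(g)u,u\rangle$ is a pointwise limit of the corresponding functions for finitely supported unit vectors $u_i\in\ell^2(\Gamma,K)$. Define operators on $\ell^2(B_N)$ by $Je_g=\pi(g)u$ and $J_ie_g=\pi_{reg}(g)u_i$, with polar decompositions $J=V|J|$ and $J_i=V_i|J_i|$. The finite matrices $J_i^*J_i$ converge to $J^*J$, so $|J_i|\to|J|$. The operators $Y_i=YVV_i^*$ satisfy $\|Y_i\|_r\leq\|Y\|_r$ and
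\[
Y_i\pi_{reg}(g)u_i=YV|J_i|e_g\longrightarrow Y\pi(g)u\qquad(g\in B_N).
\]
Thus \eqref{key} passes to the limit.
\end{proof}

\begin{cor}\label{weights}
Let $\pi$ be tempered and let $p>1$. Let $\rho$ be a finite sum of functions
\begin{equation}\label{form}
g\longmapsto|\langle X\pi(g)^{-1}u,\pi(g)^{-1}w\rangle|,\qquad X\in\ell^p(H),\quad u,w\in H.
\end{equation}
Then $\rho$ has properties b) and c) of Proposition \ref{criterion}.
\end{cor}

\begin{proof}
One has $|\langle Xv,v'\rangle|\leq\||X|^{1/2}v\|\cdot\||X^*|^{1/2}v'\|$. The Cauchy--Schwarz inequality and Theorem \ref{coeff} with $r=2p$ give
\begin{equation}\label{bilinear}
\sum_{g\in B_N}|\langle X\pi(g)^{-1}u,\pi(g)^{-1}w\rangle|^p\leq C_{2p}(N+1)\|X\|_p^p\|u\|^p\|w\|^p.
\end{equation}
This proves b). For c), write each $X$ as the sum of an operator of finite rank and an operator of small $\ell^p$-norm. Accordingly $\rho\leq\rho'+\rho''$. For a fixed $p_0\in(1,p)$ we have
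\[
\min\{\rho,t\}^p\leq2^{p-1}\big(t^{p-p_0}(\rho')^{p_0}+(\rho'')^p\big).
\]
By \eqref{bilinear} we can choose the decomposition so that the second term contributes at most $\epsilon(N+1)/2$ to the sum over $B_N$, for all $N$. By \eqref{bilinear} with the exponent $p_0$, the same holds for the first term once $t$ is small enough.
\end{proof}

\subsection{Operators of nonzero index}

For a measure $\nu$ on $\Gamma$ let $\nu_x$ be the mass of the set of descendants of $x$.

\begin{lemma}\label{frostman}
Every $(n,D)$-chain with $n>2D$ carries a probability measure $\nu$ such that $\nu_x\leq C(D)\lambda^{|x|}$ for all $x\in\Gamma$.
\end{lemma}

\begin{proof}
Let $(g_0,\ldots,g_m)$ be the chain and put $\varphi(g)=d_v(g_0,g)$. Since $n>2D$ we have $g_0\neq g_m$, so $\varphi(g_m)\geq\lambda^D/4$ by \eqref{visual}. At each step $\varphi$ changes by at most $\lambda^{n-2D}$. For $0<t\leq\varphi(g_m)$ let $g[t]$ be the first point of the chain at which $\varphi\geq t$. Then $t\leq\varphi(g[t])\leq t+\lambda^{n-2D}$. If $g[t]$ and $g[t']$ are descendants of $x$, then $|x|\leq n+D$ and
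\[
|t-t'|\leq\lambda^{|x|}+\lambda^{n-2D}\leq(1+\lambda^{-3D})\lambda^{|x|}.
\]
Take for $\nu$ the image of normalized Lebesgue measure under $t\mapsto g[t]$.
\end{proof}

Let $\pi=\pi_+\oplus\pi_-$ be a tempered representation on $H=H_+\oplus H_-$, and let $T:H_+\to H_-$ be a Fredholm operator. We extend $T$ by zero on $H_-$ and put
\[
T_g=\pi(g)T\pi(g)^{-1},\qquad X_g=T_g-T.
\]
These operators satisfy
\begin{equation}\label{cocycle}
T_{gh}-T_g=\pi(g)X_h\pi(g)^{-1}.
\end{equation}

\begin{prop}\label{separate}
Suppose that $T:H_+\to H_-$ has positive index, and that all $X_g$ lie in $\ell^r(H)$ for some $2<r<\infty$. Fix $D$ and a dense subspace $H_0\subset H$. Then there are $c'>0$ and an orthogonal projection $P$ onto a finite dimensional subspace of $H_0$ such that
\begin{equation}\label{variation}
\max_{g,h\in\omega}\|P(T_g-T_h)P\|\geq c'
\end{equation}
for every $(n,D)$-chain $\omega$ with $n$ large enough.
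\end{prop}

\begin{proof}
Let $\Pi$ be the projection onto the finite dimensional kernel of $T$ in $H_+$. There is $c>0$ such that
\begin{equation}\label{gap}
\|Tw\|\geq c\,(\|w\|-\|\Pi w\|)\qquad(w\in H_+).
\end{equation}
Let $\nu$ be the measure on $\omega$ given by Lemma \ref{frostman}. Note that $\sum_{|x|=l}\nu_x\leq1$. For $Y\in\ell^r(H)$ and $\|v\|\leq1$, H\"older's inequality and Theorem \ref{coeff} give
\begin{equation}\label{tails}
\sum_{|x|=l}\nu_x\|Y\pi(x)^{-1}v\|\leq\beta_l\|Y\|_r,\qquad\beta_l=\big(C(D)\,C_r\,(l+1)\lambda^l\big)^{1/r}.
\end{equation}
The sequence $(\beta_l)$ is summable and does not depend on $n$ or $\omega$. Put $\epsilon=c/24$. Choose $L$, and then $P$, such that
\[
\sum_{l\geq L}\beta_l\sum_{s\in S}\|X_s\|_r\leq\epsilon,\qquad
\sum_{l\geq L}\beta_l\|\Pi\|_r\leq\frac12,\qquad
\max_{|x|=L}\|X_x-PX_xP\|\leq\epsilon.
\]
The last choice is possible because the $X_x$ are compact.

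Let $n>L+2D$. For $g\in\omega$, expand $X_g-X_{g(L)}$ by \eqref{cocycle} along the ancestors of $g$. Then \eqref{tails} yields $\int\|(X_g-X_{g(L)})v\|\,d\nu(g)\leq\epsilon$ whenever $\|v\|\leq1$. Using this for both $v$ and $Pv$ we get
\begin{equation}\label{compress}
\int\|X_gv-PX_gPv\|\,d\nu(g)\leq3\epsilon\qquad(\|v\|\leq1).
\end{equation}

The average $\int T_h\,d\nu(h)$ is a compact perturbation of $T$. It has positive index as an operator from $H_+$ to $H_-$, so it annihilates a unit vector $v\in H_+$. Since $\nu(\{x\})\leq\nu_x$, the estimate \eqref{tails} gives $\int\|\Pi\pi(g)^{-1}v\|\,d\nu(g)\leq1/2$. By \eqref{gap} and \eqref{compress},
\begin{align*}
\frac c2\leq\int\|T_gv\|\,d\nu(g)&\leq\iint\|(T_g-T_h)v\|\,d\nu(g)\,d\nu(h)\\
&\leq6\epsilon+\max_{g,h\in\omega}\|P(T_g-T_h)P\|.
\end{align*}
This proves \eqref{variation} with $c'=c/4$.
\end{proof}

We arrive at the lower bound.

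\begin{theorem}\label{lower}
Let $(\pi_\pm,H_\pm)$ be tempered representations of $\Gamma$ and let $0<p<\infty$. Let $T:H_+\to H_-$ be a Fredholm operator of nonzero index such that $\pi_-(g)T-T\pi_+(g)$ is of Schatten class $\ell^p$ for all $g\in\Gamma$. If $p>1$, or if $\pi_+$ and $\pi_-$ are subregular, then $p>Q$.
\end{theorem}

\begin{proof}
Passing to $T^*$ if necessary, we may assume that the index is positive. Fix $D$ and apply Proposition \ref{separate} with $r=\max\{p,3\}$. Let $(u_i)$ be an orthonormal basis of $PH$ and put
\[
\rho(g)=\frac1{c'}\sum_{h\in B_D}\sum_{i,j}|\langle X_h\pi(g)^{-1}u_i,\pi(g)^{-1}u_j\rangle|.
\]
By \eqref{cocycle} we have $\|P(T_{g'}-T_g)P\|\leq c'\rho(g)$ if $d(g,g')\leq D$. Any two points of an $(n,D)$-chain are joined by a sequence of distinct points of the chain with steps at most $D$. So \eqref{variation} shows that $\rho$ is admissible for the $(n,D)$-chains for all large $n$. If $p>1$, Corollary \ref{weights} and Proposition \ref{criterion} give $p>Q$.

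Suppose now that $p\leq1$ and that $H$ is an invariant subspace of $\ell^2(\Gamma,K)$. Take for $H_0$ the orthogonal projection to $H$ of the space of finitely supported vectors. Each $u\in H_0$ satisfies $\sum_{g\in\Gamma}|\langle\pi(g)u,w\rangle|^2\leq C(u)\|w\|^2$ for all $w\in H$. The $X_h$ are of trace class. Writing them as sums of operators of rank one and using Cauchy--Schwarz, we see that $\rho\in\ell^1(\Gamma)$. By admissibility there are then no $(n,D)$-chains at all for large $n$. Lemma \ref{compare} gives $Q=0<p$.
\end{proof}

\section{The bimodule of Kasparov--Skandalis}

In this section $\theta$ is an Ahlfors $q$-regular metric on $\partial\Gamma$ which is quasisymmetric to $d_v$. A family of numbers belongs to $\ell^{q,\infty}$ if, for some $C$ and all $t>0$, at most $Ct^{-q}$ of its members exceed $t$ in absolute value. The operators whose singular values have this property form an ideal $\ell^{q,\infty}(H)$. It is contained in $\ell^p(H)$ for every $p>q$.

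\subsection{Functions with summable gradient}

Let $\mathcal A_q$ be the space of $f\in C(\overline\Gamma)$ such that $(f(gs)-f(g))_{g\in\Gamma,\,s\in S}$ belongs to $\ell^{q,\infty}$. It is invariant under left translations. The following lemma is essentially known: see \cite{El}, \cite{BP} for $\ell^p$ and \cite{BS} for weak type estimates. We include the short proof.

\begin{lemma}\label{dense}
The space $\mathcal A_q$ is dense in $C(\overline\Gamma)$.
\end{lemma}

\begin{proof}
By \eqref{visual} and \eqref{xig} there is $C_1$ such that the closed $d_v$-ball $O_g\subset\partial\Gamma$ with centre $\xi_g$ and radius $C_1\lambda^{|g|}$ contains $\xi_{gs}$ for all $s\in S$. By uniform perfectness its $d_v$-diameter is comparable to $\lambda^{|g|}$. Let $r_g$ be its $\theta$-diameter.

Two facts follow from \eqref{qs}. First, $O_g$ contains the open $\theta$-ball of radius $r_g/(2\eta(1))$ around $\xi_g$. Second, if $O_g$ meets $O_h$, then comparing distances from a common point gives
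\[
r_h\leq2\eta(C\lambda^{|h|-|g|})\,r_g.
\]
So if $O_g$ meets $O_h$ and $r_g,r_h\in(t,2t]$, then $||g|-|h||$ is bounded independently of $t$. By \eqref{visual} and \eqref{xig}, so is $d(g,h)$. The sets $O_g$ with $r_g\in(t,2t]$ thus have bounded overlap, and each has measure at least $ct^q$. There are therefore at most $Ct^{-q}$ such elements $g$. Summing over dyadic intervals gives $(r_g)\in\ell^{q,\infty}$.

Let $u$ be a $\theta$-Lipschitz function on $\partial\Gamma$. The formula $f(g)=u(\xi_g)$ extends it continuously to $\overline\Gamma$, and $|f(gs)-f(g)|\leq\operatorname{Lip}(u)\,r_g$. Hence $f\in\mathcal A_q$. The lemma follows because Lipschitz functions are dense in $C(\partial\Gamma)$ and $\mathcal A_q$ contains the finitely supported functions on $\Gamma$.
\end{proof}

\subsection{Approximation of the bimodule}

Fix a large integer $R$. A {\bf simplex} is a nonempty set $\sigma=\{x_0,\ldots,x_n\}\subset\Gamma$ of diameter at most $R$. Let $\mathcal H\subset\Lambda^*(\ell^2(\Gamma))$ be the closed span of the corresponding unit vectors $e_\sigma=e_{x_0}\wedge\cdots\wedge e_{x_n}$, graded by the parity of $n$. Let $P_\sigma$ be the projection onto $\C e_\sigma$. Left translation defines a representation $U$ on $\mathcal H$, which is subregular because simplices have finite stabilizers. Two simplices are {\bf adjacent} if one is obtained from the other by adding a vertex.

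\begin{theorem}[Kasparov--Skandalis \cite{KS}, Cabrera--Puschnigg \cite{CP}]\label{KSCP}
There are odd selfadjoint operators $F_x$, $x\in\Gamma$, of norm one on $\mathcal H$ with the following properties.
\begin{itemize}
\item[a)] $U_gF_xU_g^{-1}=F_{gx}$, and $P_\tau F_xP_\sigma=0$ unless $\sigma$ and $\tau$ are adjacent.
\item[b)] The functions $x\mapsto P_\tau F_xP_\sigma$ extend continuously to $\overline\Gamma$.
\item[c)] The operators $1-F_x^2$ and $F_x-F_{x'}$ are compact, and $(\mathcal H,U,F_e)$ represents the Gamma element $\gamma\in KK^\Gamma(\C,\C)$.
\end{itemize}
\end{theorem}

These are the operators of \cite[Theorem 4.8]{CP}. Assertion b) follows from \cite[Proposition 4.2]{CP}, which shows that $\|F_xe_\sigma-F_{x'}e_\sigma\|$ decays exponentially in $\min_{z\in\sigma}(x|x')_z$. Their class is identified in \cite[Proposition 5.1 and Theorem 5.2]{CP}.

\begin{lemma}\label{smooth}
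For each $\epsilon>0$ there are odd selfadjoint operators $F'_x$ which satisfy \ref{KSCP} a) and $\|F'_x-F_x\|\leq\epsilon$, and such that
\begin{equation}\label{entries}
\big(\|P_\tau(F'_s-F'_e)P_\sigma\|\big)_{\sigma,\tau}\in\ell^{q,\infty}\qquad\text{for all }s\in S.
\end{equation}
\end{lemma}

\begin{proof}
There are finitely many orbits of adjacent pairs $\sigma\subset\tau$. Choose one pair in each orbit. The function $f(x)=P_\tau F_xP_\sigma$ takes its values in a complex line and is equivariant under the finite stabilizer of the pair. Approximate it uniformly by a function of class $\mathcal A_q$, using Lemma \ref{dense}, and average over the stabilizer. This gives an equivariant approximation $f'$ of class $\mathcal A_q$. Put
\[
P_{g\tau}F'_xP_{g\sigma}=U_gf'(g^{-1}x)U_g^{-1},
\]
define the transposed entries by selfadjointness, and let all other entries vanish. A simplex is adjacent to a bounded number of others, so $\|F'_x-F_x\|\leq\epsilon$ if the approximations are close enough. The entry of $F'_s-F'_e$ at $(g\tau,g\sigma)$ has norm $\|f'(g^{-1}s)-f'(g^{-1})\|$, which gives \eqref{entries}.
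\end{proof}

\subsection{The Fredholm module}

Let $(H,\pi,G)$ be a Fredholm module over $C^*_r(\Gamma)$, with $\pi$ unital and $G$ a selfadjoint contraction. To treat both parities together, we regard an odd module as a graded Hilbert module over the Clifford algebra $\C_1$. In that case all operators below are taken $\C_1$-linear. On the graded tensor product $\mathcal H\hot H$ we consider the subregular representation $V=U\otimes\pi$ and the operator $\widehat F=F_e\hot1$.

\begin{prop}\label{operator}
There is a bounded odd selfadjoint operator $\Phi$ on $\mathcal H\hot H$ such that
\begin{itemize}
\item[a)] $\Phi^2\geq\frac19$ and $\widehat F\Phi+\Phi\widehat F\geq-\frac13$ modulo compact operators;
\item[b)] $(\Phi-1\hot G)(P_\sigma\hot1)$ is compact for every simplex $\sigma$;
\item[c)] $[\Phi,V_g]\in\ell^{q,\infty}(\mathcal H\hot H)$ for all $g\in\Gamma$.
\end{itemize}
\end{prop}

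\begin{proof}
For a homogeneous operator $b$ on $H$ put
\[
b_\sigma=\frac1{|\sigma|}\sum_{g\in\sigma}\pi(g)b\pi(g)^{-1},\qquad
\widetilde b=\sum_\sigma P_\sigma\hot b_\sigma,\qquad
\osc(b)=\max_{g\in B_R}\|[\pi(g),b]\|.
\]
The operator $\widetilde b$ commutes with $V$. If $\sigma\cup\{g\}$ is a simplex, then $b_\sigma$ is within $\osc(b)$ of $\pi(g)b\pi(g)^{-1}$. The graded commutator $[\widehat F,\widetilde b]$ has the blocks $P_\tau F_eP_\sigma\hot(b_\sigma-b_\tau)$. Hence
\begin{equation}\label{almost}
\|\widetilde{b_1}\widetilde{b_2}-\widetilde{b_1b_2}\|\leq\osc(b_1)\|b_2\|,\qquad\|[\widehat F,\widetilde b]\|\leq C(R)\osc(b).
\end{equation}

Let $k$ run through an approximate unit of the compact operators on $H$ which consists of even positive contractions of finite rank and is quasicentral for $G$ and $\pi(\Gamma)$. Put $b=(1-k)G(1-k)$. Since $G^2-1$ and the $[G,\pi(g)]$ are compact, the numbers
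\[
\osc(k),\qquad\osc(b),\qquad\|[k,b]\|,\qquad\|b^2-(1-k)^4\|
\]
tend to zero. By \eqref{almost}, the following relations hold up to errors whose norms tend to zero: $\widetilde k$ commutes with $\widehat F$ and $\widetilde b$, the operators $\widehat F$ and $\widetilde b$ anticommute, and $\widetilde b^{\,2}=(1-\widetilde k)^4$. Moreover $\widetilde k(K\hot1)$ is compact for every compact operator $K$ on $\mathcal H$, in particular for $K=1-F_e^2$. So $\Phi_0=\widetilde k\widehat F\widetilde k+\widetilde b$ satisfies
\[
\Phi_0^2=\widetilde k^4+(1-\widetilde k)^4+o(1),\qquad\widehat F\Phi_0+\Phi_0\widehat F=2\widetilde k^2+o(1)
\]
in the Calkin algebra. As $t^4+(1-t)^4\geq1/8$, we can fix $k$, and then $F'$ as in Lemma \ref{smooth}, so that
\begin{equation}
\Phi=\widetilde k\,(F'_e\hot1)\,\widetilde k+\widetilde b
\end{equation}
satisfies a). Assertion b) holds because $k_\sigma$ and $b_\sigma-G$ are compact.

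It suffices to check c) for $s\in S$. We have
\[
V_s\Phi V_s^{-1}-\Phi=\sum_{\sigma,\tau}P_\tau(F'_s-F'_e)P_\sigma\hot k_\tau k_\sigma.
\]
The blocks have rank at most $|B_R|\operatorname{rank}(k)$, and their norms belong to $\ell^{q,\infty}$ by \eqref{entries}. Each row and each column contains a bounded number of nonzero blocks. The operator is therefore a finite sum of operators with at most one of these blocks in each row and column. The singular values of such a summand are those of its blocks. This proves c).
\end{proof}

By a), the kernel of $\Phi$ is finite dimensional and $\Phi$ is invertible on its orthogonal complement. So $\sgn\Phi$ is odd and selfadjoint, and $1-(\sgn\Phi)^2$ has finite rank.

\begin{lemma}\label{sign}
One has $[\sgn\Phi,V_g]\in\ell^{q,\infty}(\mathcal H\hot H)$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $\ker\Phi$, and write $\Phi^2+\Pi=c(1-Z)$ with $c>0$ and $\|Z\|<1$. Then $[Z,V_g]\in\ell^{q,\infty}$ and $\sgn\Phi=c^{-1/2}\Phi(1-Z)^{-1/2}$. The binomial series, whose coefficients $c_m$ lie in $[0,1]$, gives
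\[
[(1-Z)^{-1/2},V_g]=\sum_{m\geq1}c_m\sum_{j=0}^{m-1}Z^j[Z,V_g]Z^{m-1-j}.
\]
By the Aoki--Rolewicz theorem, $\ell^{q,\infty}$ has an equivalent complete quasinorm whose $\alpha$-th power is subadditive for some $\alpha>0$. Since $\sum_mm\|Z\|^{\alpha(m-1)}<\infty$, the series converges in $\ell^{q,\infty}$.
\end{proof}

\section{The Gamma element}

We write Kasparov products from left to right, and we denote by $j_r$ the reduced descent homomorphism \cite{Ka}. The element $\gamma\in KK^\Gamma(\C,\C)$ is an idempotent. It restricts to $1$ on finite subgroups and factors as $\gamma=\beta\circ\alpha$ through a proper $\Gamma$-algebra $A$. The {\bf reduced Gamma element} is
\[
\gamma_r=j_r(\beta)\circ\iota(\alpha)\in KK(C^*_r(\Gamma),\C),
\]
where $\iota:KK^\Gamma(A,\C)\to KK(A\rtimes\Gamma,\C)$ is the canonical isomorphism. It does not depend on the factorization and pulls back to $\gamma$ \cite[Proposition 5.1]{CP}. In particular its index is one.

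The {\bf $\gamma$-part} $\gamma K^*(C^*_r(\Gamma))$ is the range of the idempotent map $z\mapsto j_r(\gamma)\circ z$. Since $\gamma=(\gamma\circ\beta)\circ\alpha$ is again a factorization, we have $j_r(\gamma)\circ\gamma_r=\gamma_r$. So $\gamma_r$ belongs to the $\gamma$-part.

The next proof is the criterion of Connes and Skandalis \cite{CS} with a relaxed positivity condition. Such relaxations also appear in \cite{KvS} and \cite{vD}.

\begin{prop}\label{product}
Let $(H,\pi,G)$ represent $z\in K^*(C^*_r(\Gamma))$, and let $\Phi$ be as in Proposition \ref{operator}. Then $(\mathcal H\hot H,V,\sgn\Phi)$ represents $j_r(\gamma)\circ z$.
\end{prop}

\begin{proof}
By Theorem \ref{KSCP}, $j_r(\gamma)$ is represented by $F_e\otimes1$ on $\mathcal H\otimes C^*_r(\Gamma)$, with the diagonal action of $\Gamma$. The interior tensor product of this module with $H$ is $(\mathcal H\hot H,V)$. Property \ref{operator} b) says that $\Phi$ is a $G$-connection. So is $\sgn\Phi$, by continuous functional calculus and the compactness of $G^2-1$.

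The construction of the Kasparov product \cite[14.6.2 and 18.4.3]{Bl} now represents $j_r(\gamma)\circ z$ by an operator which agrees modulo compact operators with
\[
\Psi=M^{1/4}\widehat FM^{1/4}+(1-M)^{1/4}(\sgn\Phi)(1-M)^{1/4}.
\]
Here $0\leq M\leq1$ is an even operator supplied by Kasparov's technical theorem. It commutes modulo compact operators with $\widehat F$, $\sgn\Phi$ and $V(\Gamma)$. We may require this for $\Phi$ as well, because a connection has compact graded commutators with the compact operators of the first module. In the Calkin algebra we find
\[
\Psi\Phi+\Phi\Psi=M^{1/4}(\widehat F\Phi+\Phi\widehat F)M^{1/4}+2(1-M)^{1/2}|\Phi|\geq-\tfrac13,
\]
and therefore, for $0\leq t\leq1$,
\[
\big(t\Psi+(1-t)\Phi\big)^2\geq t^2-\tfrac13t(1-t)+\tfrac19(1-t)^2>0.
\]
The odd selfadjoint operators $t\Psi+(1-t)\Phi$ thus have a common gap around zero in their essential spectra, and they commute with $V(\Gamma)$ modulo compact operators. Apply to them an odd continuous function which equals the sign function outside that gap. This gives an operator homotopy between compact perturbations of $\sgn\Phi$ and $\Psi$.
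\end{proof}

We call a Fredholm module {\bf $(q,\infty)$-summable} if it satisfies the summability conditions with $\ell^{q,\infty}$ in place of $\ell^p$. We can now state the main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary hyperbolic group and let $Q$ be the conformal dimension of its boundary. Summability is understood over $\C\Gamma$.
\begin{itemize}
\item[a)] Let $p>1$. Then $\gamma_r$ is represented by a $p$-summable Fredholm module if and only if $p>Q$.
\item[b)] Let $p>0$. Then $\gamma_r$ is represented by a $p$-summable Fredholm module with subregular representation if and only if $p>Q$.
\item[c)] If $p>Q$, every class in $\gamma K^*(C^*_r(\Gamma))$ has a $p$-summable representative. If the conformal dimension is attained, every such class has a $(Q,\infty)$-summable representative.
\item[d)] If $Q>1$, no class of nonzero index in $K^0(C^*_r(\Gamma))$ has a $Q$-summable representative.
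\end{itemize}
\end{theorem}

\begin{proof}
Suppose that there is an Ahlfors $q$-regular metric quasisymmetric to $d_v$. By Proposition \ref{product} and Lemma \ref{sign}, every class $z=j_r(\gamma)\circ z$ has a $(q,\infty)$-summable representative with subregular representation. If $p>Q$ we can take $q<p$, and if the conformal dimension is attained we can take $q=Q$. This proves c), and also the sufficiency in a) and b).

Conversely, let $(H_\pm,\pi,F)$ be a $p$-summable module of nonzero index over $C^*_r(\Gamma)$. Its representation is tempered, so Theorem \ref{lower} applies to the component $T:H_+\to H_-$ of $F$. This proves d), and also the necessity in a) and b).
\end{proof}

The second half of the proof does not use the condition on $F-F^*$. It therefore applies equally to the weak Fredholm modules of \cite{CP}.

For a-T-menable groups one has $\gamma=1$ \cite{HK}. This gives the optimal form of the uniform summability results of \cite{EN} for reduced group $C^*$-algebras, with no condition on torsion, on the boundary or on the Euler characteristic.

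\begin{cor}
Let $\Gamma$ be a non-elementary a-T-menable hyperbolic group and let $p>1$. Then all classes in $K^*(C^*_r(\Gamma))$ have representatives which are $p$-summable over $\C\Gamma$ if and only if $p>Q$.
\end{cor}

For the symmetric spaces of rank one the conformal dimension is attained, and it was computed by Pansu \cite{Pa}.

\begin{cor}
Let $\Gamma$ be a cocompact lattice in $SO(n+1,1)$, $SU(n,1)$ or $Sp(n,1)$ with $n\geq2$, or in $F_{4(-20)}$. Put $Q=n$, $2n$, $4n+2$ or $22$, respectively. Then $\gamma_r$ has a representative which is $(Q,\infty)$-summable over $\C\Gamma$, but none which is $Q$-summable over $\C\Gamma$.
\end{cor}

\end{document}
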